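\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{{\rm d}}
\newcommand{\ex}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\uv}{{\mathbf e}}
\newcommand{\bO}{{\mathbf O}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Dimerization on the square lattice]{Dimerization in square-lattice quantum spin systems with $O(n)$ symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quantum spins on $\Z^2$ with $O(n)$-invariant nearest-neighbor interactions. For $n$ large, we prove that translation invariance is spontaneously broken in the ground state, throughout the reflection positive range of parameters. This range contains the $SU(n)$ Heisenberg antiferromagnet, for which Read and Sachdev predicted a valence bond solid in 1989, and the $O(n)$ Heisenberg antiferromagnet.
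\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When quantum fluctuations destroy the magnetic order of an antiferromagnet, the spins bind into singlets. On a chain there are two ways of pairing neighbors, and there are now several proofs that the ground state may select one of them. On the square lattice there are exponentially many pairings, and the system resonates among them. It could form a crystal of singlets (a valence bond solid), or it could remain a liquid. We prove that the $O(n)$-invariant models form a crystal when $n$ is large. Our main result is long-range order at momentum $(\pi,0)$ (Theorem \ref{thm main}). It implies that there are at least four ground states in infinite volume (Theorem \ref{thm states}).

The models are defined in Section \ref{sec model}, their expected behavior is recalled in Section \ref{sec phd}, and the results are stated in Section \ref{sec result}. Section \ref{sec links} sets up a graphical representation. In Section \ref{sec sym} we show that states of low energy are almost reflection symmetric. This gives infrared bounds (Section \ref{sec IR}), which we combine with a height function to prove dimerization (Section \ref{sec proof}).

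\subsection{A family of $O(n)$-invariant models on the square lattice}
\label{sec model}

Let $\Lambda=(\Z/L\Z)^2$, where $L$ is a multiple of $8$, and let $\mathcal H=(\C^n)^{\otimes\Lambda}$. On $\C^n\otimes\C^n$, let $T$ exchange the two factors and let $Q$ be the projection onto $\psi=n^{-1/2}\sum_a|a,a\rangle$. The Hamiltonian is the sum over nearest-neighbor edges
\begin{equation}
H=-\sum_e h_e,\qquad h=Q+uT,\qquad |u|\le 1/n .
\end{equation}
These are the interactions of \cite{BMNU}, near the point called B' there. The condition on $u$ says that $h$ is a sum of terms $C\otimes C$ with $C$ real, which is the usual condition for reflection positivity.

At $u=0$ this is the $SU(n)$ Heisenberg antiferromagnet, with the fundamental representation on one sublattice and its conjugate on the other. It is unitarily equivalent to the singlet-projector model of spin $(n-1)/2$. At $u=-1/n$ it is the Heisenberg antiferromagnet for the vector representation of $O(n)$.

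We write $\langle\cdot\rangle$ for the zero-temperature state on $\Lambda$, that is, the normalized trace over the ground states. The translate of an operator $A$ by $x$ is $A_x$, and $\uv_1,\uv_2$ are the unit vectors.

\subsection{The expected ground states}
\label{sec phd}

For $n=2$ and $u=0$ one expects N\'eel order. For large $n$, almost every spin is in the state $\psi$ with one of its neighbors. At leading order all dimer coverings of the lattice have the same energy. At order $1/n$, two parallel dimers on a plaquette can rotate. The formal effective Hamiltonian is the quantum dimer model of Rokhsar and Kivelson \cite{RK}, with no potential term.

Read and Sachdev \cite{RS1,RS2}, building on work of Haldane \cite{Hal}, predicted that the $SU(n)$ model is a valence bond solid for large $n$. Simulations find this phase for $n\ge5$ \cite{HKT}. The effective model has no small parameter and no classical ground state to expand around. This is why large $n$ does not make the problem perturbative, in contrast with the chain.

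\subsection{Our result about dimerization}
\label{sec result}

\begin{theorem}
\label{thm main}
For every $\eps>0$ there exist $n_0$, $L_0$, and a self-adjoint polynomial $A$ in finitely many of the projections $Q_e$, with the following property. For all $n\ge n_0$, $|u|\le1/n$, and $L\ge L_0$, we have $\|A\|\le1+\eps$ and
\[
\Bigl\langle\Bigl(\frac1{|\Lambda|}\sum_{x\in\Lambda}(-1)^{x_1}A_x\Bigr)^2\Bigr\rangle\ \ge\ \frac12-\eps .
\]
\end{theorem}

The polynomial does not depend on $n$, $u$, or $L$. It is written down in Section \ref{sec order}.

\begin{theorem}
\label{thm states}
Take $A$ and $n_0$ as above, with $\eps=\frac14$. For all $n\ge n_0$ and $|u|\le1/n$, the model on $\Z^2$ has a ground state $\omega$ that is invariant under $O(n)$ and under translations by $2\uv_1$ and $\uv_2$, and that satisfies
\[
\omega(A_0)-\omega(A_{\uv_1})\ge1 .
\]
Translating and rotating $\omega$ gives four distinct ground states.
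\end{theorem}

We do not decide whether the pure states have columnar or plaquette structure. We also do not prove that $A$ can be replaced by a single $Q_e$, nor that there is a spectral gap.

For chains, the case $u=0$ was studied by Aizenman and Nachtergaele \cite{AN}. Dimerization was proved by Nachtergaele and Ueltschi for $n\ge17$ \cite{NU}, and by Aizenman, Duminil-Copin and Warzel for all $n\ge3$ \cite{ADW}. Bj\"ornberg, M\"uhlbacher, Nachtergaele and Ueltschi \cite{BMNU} treated small $u$ of either sign and large $n$, and Bj\"ornberg and Ryan \cite{BR1} covered a much larger region. In higher dimensions, \cite{BMNU} points to magnetic order rather than dimerization, and such order does occur for small $n$ \cite{Uel}.

Two earlier results are closest to ours. Bj\"ornberg and Ryan \cite{BR2} proved that spin correlations decay exponentially in any dimension, for reflection positive models with $u\ge0$ and $n$ large. This excludes magnetic order but does not distinguish a crystal from a liquid. Giuliani and Lieb \cite{GL} proved columnar order in the quantum dimer model when an attractive potential dominates the kinetic term. That is the regime opposite to the one that arises here.

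Our proof relies on reflection positivity \cite{DLS,FILS}. Gaussian domination in its usual form does not apply to the operators $Q_e$, because the interaction across a reflection plane contains no term that is quadratic in them. Theorem \ref{thm sym} is a substitute. It gives infrared bounds that are uniform in $n$, and we use them twice. First, they show that the dimer measure obtained as $n\to\infty$ has a height function of bounded variance, which forces long-range order. Second, they carry this order back to finite $n$.

We borrow several ideas. The polar decomposition in Lemma \ref{lem polar} comes from \cite{KLS}. Lemma \ref{lem odd} is a relative of the sliding-scale infrared bound of \cite{AD}. The treatment of products in Section \ref{sec products} is Smolyak's construction \cite{Smo}. That bounded fluctuations force translation symmetry breaking was shown in one dimension by Aizenman, Goldstein and Lebowitz \cite{AGL}. Our order parameter is a lattice version of the monopole operator of \cite{Hal,RS2}.

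\section{Graphical representation and reflection positivity}
\label{sec links}

Let $K=-H$ and let $\lambda$ be its largest eigenvalue. We set
\[
S_t=\ex^{t(K-\lambda)},\qquad \cE=n(\lambda-K),\qquad P_\eps=1[\cE\le\eps].
\]
Thus $\cE$ is the excitation energy in units of $1/n$. Let $\Omega$ be the normalized direct sum of an orthonormal basis of ground states, so that $\|X\Omega\|^2=\langle X^*X\rangle$. Constants $C,c$ never depend on $n$, $u$, or $L$. For operators, $O(\cdot)$ refers to the operator norm.

\subsection{Almost commuting bond operators}

If two distinct edges share a site, then $Q_eQ_{e'}Q_e=n^{-2}Q_e$. Hence
\begin{equation}
\label{almost}
\|Q_eQ_{e'}\|=1/n,\qquad \|h_eQ_{e'}\|\le2/n,\qquad [K,Q_e]=O(1/n).
\end{equation}
The norm of a sum of projections $Q_e$ equals that of the block matrix $(Q_eQ_{e'})$. For at most four edges with a common site, it is therefore at most $1+3/n$. Writing $K_x=\sum_{e\ni x}h_e$, and using a dimer covering as a trial state, we get
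\begin{equation}
\label{star}
K_x\le1+\frac7n,\qquad \lambda\ge|\Lambda|\Bigl(\frac12-\frac2n\Bigr),\qquad \sum_{e\ni x}\langle Q_e\rangle=1+O(1/n).
\end{equation}

Choose a Hilbert--Schmidt orthonormal basis of the real $n\times n$ matrices. We require each element to be symmetric or antisymmetric, and one element to be a multiple of the identity. Multiply the symmetric elements by $(\frac1n+u)^{1/2}$ and the antisymmetric ones by $(\frac1n-u)^{1/2}$, and call the results $C^\alpha$. Then
\[
h=\sum_\alpha C^\alpha\otimes C^\alpha,\qquad \Psi(X):=\sum_\alpha (C^\alpha)^*XC^\alpha=\tfrac1n(\Tr X)1+uX^{\mathsf t}.
\]
Each $C^\alpha$ is an eigenvector of $\Psi$, with eigenvalue $1+u$ or $\pm u$. We will use the following variant of $Q$:
\begin{equation}
\label{def B}
B:=h-\frac{(\Psi\otimes{\rm id})(h)}{1+u}=\sum_\alpha b_\alpha\, C^\alpha\otimes C^\alpha .
\end{equation}
Here $0\le b_\alpha\le2$. The partial transpose of $h$ is $\frac1nT+unQ$, so $B=Q+O(1/n)$.

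The maps $v\mapsto\sum_\alpha C^\alpha v\otimes|\alpha\rangle$ and $v\mapsto\sum_\alpha (C^\alpha)^*v\otimes|\alpha\rangle$ have norm at most $\sqrt2$. We refer to the following consequence as the \emph{label bound}. Suppose that a product of operators contains a fixed number of pairs $C^\alpha\cdots C^\alpha$, and that the label of each pair is summed with bounded weights. Then the sum has norm at most $C$ times the product of the norms of the other factors.

\subsection{Links}

A \emph{link} is a triple $(e,\alpha,t)$ consisting of an edge, a label, and a time. The Dyson expansion writes $\Tr\ex^{\beta K}$ as an integral over finite sets of links. The weight of a set is the trace of the time-ordered product of the operators $h^\alpha_e=(C^\alpha\otimes C^\alpha)_e$. These weights are real but may be negative.

Let $\E_\beta$ be the normalized integral and let $\E$ be its limit as $\beta\to\infty$. We only apply $\E$ to polynomials in sums over links in a bounded time interval. It is determined by the joint intensity of distinct links at times $t_1<\dots<t_k$, which is
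\begin{equation}
\label{intensity}
\langle h^{\alpha_k}_{e_k}S_{t_k-t_{k-1}}\cdots S_{t_2-t_1}h^{\alpha_1}_{e_1}\rangle .
\end{equation}

\emph{Column $j$} is the set $\{x_1=j\}$, and \emph{plane $j$} lies between columns $j$ and $j+1$. The reflection $\theta:x_1\mapsto1-x_1$ fixes planes $0$ and $L/2$. The edges cut by these two planes are the \emph{crossing edges}.

Given the crossing links, the trace is a product of two real traces, one for each half of the torus. Therefore
\begin{equation}
\label{RP}
\E_\beta[F\,\theta F]\ge0
\end{equation}
for every real function $F$ of the links in one half and the crossing links. The same holds for $\E$, and for all other planes in both directions.

\subsection{Two consequences of reflection positivity}

The first lemma says that an unpaired spin costs energy.

\begin{lemma}
\label{lem monomer}
For every site $x$, we have $1-K_x\le2(\lambda-K)+C/n$.
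\end{lemma}

\begin{proof}
Tile $\Lambda$ by $4\times4$ blocks, with $x$ in the interior of one block. Let $F=2^{-k}$, where $k$ is the number of links at $x$. The chessboard estimate \cite{FILS}, a consequence of \eqref{RP}, states that $\E_\beta F\le(\E_\beta F^{\rm all})^{16/|\Lambda|}$, where $F^{\rm all}$ is the product of the reflected copies of $F$ in all blocks.

Let $\mathcal X$ be the set of the $|\Lambda|/16$ images of $x$. Taking $\beta\to\infty$ and using \eqref{star}, we obtain
\[
\lambda_{\max}(K-\tfrac12K_x)-\lambda\le\frac{16}{|\Lambda|}\Bigl(\lambda_{\max}\Bigl(\frac12\sum_{y\notin\mathcal X}K_y\Bigr)-\lambda\Bigr)\le-\frac12+\frac Cn .\qedhere
\]
\end{proof}

\begin{lemma}
\label{lem odd}
Let $D$ be a real function of the links on edges that touch column $0$ or column $1$, with $\theta D=-D$. Let $d(j)=\E[D\,D_{j\uv_1}]$. Then, for all $p\in\frac{2\pi}L\Z$,
\[
\hat d(p):=\sum_{j=0}^{L-1}d(j)\cos(pj)\le11\max_j|d(j)| .
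\]
\end{lemma}

\begin{proof}
We have $\theta D_{j\uv_1}=-D_{-j\uv_1}$. By \eqref{RP}, the matrix $(-d(i+j))_{1\le i,j<L/2}$ is positive semidefinite. Consider the linear functional $y^j\mapsto-d(j+2)$ on real polynomials of degree at most $\ell=L-4$. It is nonnegative on squares, and hence on all polynomials that are nonnegative on $\mathbb R$.

Let $P(y)=\sum_{j=0}^\ell\cos(p(j+2))y^j$. For $|y|<1$ and $z=y\ex^{\ii p}$,
\[
P(y)=\operatorname{Re}\frac{\ex^{2\ii p}-\ex^{-2\ii p}y^\ell z}{1-z}\ge\operatorname{Re}\frac{1-y^\ell z}{1-z}-4=y^\ell+(1-y^\ell)\operatorname{Re}\frac1{1-z}-4\ge-4 .
\]
We used $|\ex^{2\ii p}-1|=2|\sin p|\le2|1-z|$. Since $P(y)=y^\ell P(1/y)$, the polynomial $P(y)+4(1+y^\ell)$ is nonnegative on $\mathbb R$. Applying the functional gives $\sum_{j=2}^{L-2}d(j)\cos(pj)\le8\max|d|$. Three terms of $\hat d(p)$ remain.
\end{proof}

\section{States of low energy are reflection symmetric}
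\label{sec sym}

\subsection{Observables}

Fix $\rho\in(0,1]$ and set $t_0=\rho n$. We assume that $t_0\ge8$. Fix a smooth probability density $w$, supported in $[\frac14,\frac34]$ and symmetric about $\frac12$. Let
\[
w_0(t)=\frac{w(t/t_0)}{t_0},\qquad [X]=\int w_0(t)\,S_{t_0-t}XS_t\,\dd t .
\]

Let $E$ be a set of $m$ edges, and let $f$ be a real function on $\{0,1\}^E$. We view $f$ as a multilinear polynomial in variables $\eta_e$, and associate three objects with it.
\begin{itemize}
\item The operator $A_f$ is obtained by replacing $\eta_e$ by $Q_e$, and averaging over the orderings of each monomial.
\item The function $O_f$ of the links is defined as follows. Cut $[0,mt_0]$ into $m$ \emph{slots} of length $t_0$, and assign one slot to each edge. Replace $\eta_e$ by the sum of $b_\alpha w_0(t-t_e)$ over the links $(e,\alpha,t)$, where $t_e$ is the start of the slot of $e$. Then average over the $m!$ assignments.
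\item The operator $\bO_f$ is the corresponding average of time-ordered products. In each monomial, the slot of $e$ contributes $[B_e]$ if $\eta_e$ is present, and $[1]=S_{t_0}$ otherwise.
\end{itemize}
Both operators are real and symmetric. By \eqref{almost}, we have $[B_e]=Q_eS_{t_0}+O(\rho)$ and $[S_{t_0},Q_e]=O(\rho)$. Hence
\begin{equation}
\label{close}
\|(\bO_f-A_f)\Omega\|\le C_f\,\rho ,
\end{equation}
with $C_f$ depending on $f$ only. In the rest of Sections \ref{sec sym} and \ref{sec IR}, constants may depend on both $f$ and $\rho$.

\begin{theorem}
\label{thm sym}
Suppose that every edge of $E$ has an endpoint in column $0$. Let $\bD=\bO_f-\bO_{\theta f}$. Then $\|P_\eps\bD P_\eps\|\le C\eps^{3/10}$ for all $\eps\in(0,1]$.
\end{theorem}

The idea is that an observer who sees only the crossing links can measure $\bO_f$, with arbitrary precision and at a polynomial cost. What matters later is that the exponent is larger than $\frac14$ and that $C$ does not depend on $n$.

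\subsection{Operators on the crossing links}

Using $\theta$, we identify real vectors in $\mathcal H$ with real matrices $X$ on the Hilbert space of the half $\{-L/2<x_1\le0\}$. The inner product becomes the Hilbert--Schmidt one, and $\theta X=X^*$. Operators of this half act by left multiplication. A crossing edge with endpoint $x$ in this half acts by $X\mapsto\sum_\alpha C^\alpha_xX(C^\alpha_x)^*$.

Expanding in the crossing terms only, we get
\[
S_\tau X=\int M(\xi)XM(\xi)^*\,\dd\xi .
\]
The integral is over finite sets $\xi$ of crossing links in $[0,\tau]$. The matrix $M(\xi)$ is the evolution of the half, with the factors $C_x^\alpha$ inserted, and multiplied by $\ex^{-\tau\lambda/2}$.

We regard $M$ as a matrix-valued element of the real Fock space $\cF_\tau=L^2(\dd\xi)$. For operators $a,a'$ on $\cF_\tau$, define an operator on $\mathcal H$ by
\[
\Phi[a,a']X=\int(aM)(\xi)\,X\,(a'M)(\xi)^*\,\dd\xi .
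\]
Then $\Phi[1,1]=S_\tau$ and $\Phi[a^*,1]=\Phi[1,a]=\theta\,\Phi[a,1]\,\theta$. We will use bounded operators $a$, and polynomials in creation and annihilation operators. All integrals converge, because $\|M(\xi)\|$ grows at most exponentially with the number of links.

The \emph{cost} of $a$ is the seminorm
\[
\|a\|_*=\sup\max\bigl(\|aR\|,\|a^*R\|\bigr),\qquad R(\xi)=Y^{1/2}M(\xi)X^{1/2},
\]
where the supremum is over positive semidefinite unit vectors $X,Y$. Note that $\|aR\|^2=\langle Y,\Phi[a,a]X\rangle$. In particular, $\|R\|\le1$.

For consecutive time intervals the Fock space is a tensor product, and $\Phi$ is multiplicative. The map $\Phi[a,a]$ preserves positivity, so $\|\Phi[a,a]X\|\le\|a\|_*^2\|X\|$ for $X\ge0$. It follows that
\begin{equation}
\label{submult}
\|a_1\otimes a_2\|_*\le\|a_1\|_*\|a_2\|_* .
\end{equation}

\begin{lemma}
\label{lem polar}
For every real unit vector $X$,
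\[
\bigl|\langle X,(\Phi[a,1]-\Phi[1,a])X\rangle\bigr|\le2\|a\|_*\sqrt{2-2\langle X,S_\tau X\rangle}.
\]
\end{lemma}

\begin{proof}
Write $X=UY$, with $U$ orthogonal and $Y\ge0$. Let
\[
R=Y^{1/2}MY^{1/2},\qquad R'=Y^{1/2}U^*MUY^{1/2}.
\]
Then $\langle X,\Phi[a,a']X\rangle=\langle aR',a'R\rangle$. Both $R$ and $R'$ have norm at most $1$, and $\langle R',R\rangle=\langle X,S_\tau X\rangle$. So $\|R'-R\|^2\le2-2\langle X,S_\tau X\rangle$.

The quantity to be bounded is $\langle R',(a^*-a)R\rangle$. As $a^*-a$ is real and antisymmetric, it equals $\langle R'-R,(a^*-a)R\rangle$. The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\subsection{Measuring one bond}

\begin{proposition}
\label{prop probe}
Let $e$ have an endpoint in column $0$, and let $\delta\in(0,1]$. There is an operator $a$ on $\cF_{t_0}$ such that
\[
\Phi[a,1]=[B_e]+O(\delta),\qquad\|a\|_*\le C\delta^{-5/8}.
\]
\end{proposition}

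The construction depends on whether $\delta$ is larger or smaller than about $1/n$. In the first case we let the bond $e$ resonate with an auxiliary pair of spins, as in the next lemma.

\begin{lemma}
\label{lem slow}
Let $e=\{x,y\}$ lie inside column $0$, and let $8\le\tau\le n$. There is an operator $a$ on $\cF_\tau$ with operator norm $\|a\|\le Cn/\tau$ and $\Phi[a,1]=Q_eS_\tau+O(\tau/n)$.
\end{lemma}

\begin{proof}
Add two spins $x',y'$ to the system, and let $V$ be the isometry that prepares them in the state $\psi$. Consider the configurations $\gamma$ of at least four links, on the two crossing edges at $x$ and $y$, that satisfy the following conditions.
\begin{itemize}
\item The first link is at $x$, at a time $t_1\le\tau/4$. The second is at $y$, at time $t_1+r$ with $r\le1$.
\item The last link is at $x$, at a time $t_2\ge3\tau/4$. The one before is at $y$, at time $t_2-r'$ with $r'\le1$.
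\end{itemize}
Let $s=t_2-r'-t_1-r$. For such $\gamma$, set
\[
\kappa(\gamma)=\ex^{r+r'-s}\langle\psi,C(\gamma)\psi\rangle .
\]
Here $C(\gamma)$ is the time-ordered product of the matrices $C^\alpha$ of the links, acting on $x'$ or on $y'$ according to the edge. Set $\kappa=0$ for all other configurations. Let $a_0$ act as $|\emptyset\rangle\langle\kappa|$ on the links of these two edges, and as the identity on the other links.

\smallskip\noindent\emph{The norm of $a_0$.}
Suppose that $\gamma$ has $i$ links at $x$ and $j$ links at $y$. The sum of $\langle\psi,C(\gamma)\psi\rangle^2$ over labels is $\langle\psi\otimes\psi,(h^i\otimes h^j)\,\psi\otimes\psi\rangle$, where the two copies of $h$ join $x'$ and $y'$ to their duplicates.

Since $i,j\ge2$, we have $h^i=(1+u)^iQ+O(n^{-2})$, and similarly for $h^j$. The expectation of $Q\otimes Q$ is $n^{-2}$. So the sum over labels is at most $Cn^{-2}(1+\frac1n)^{i+j}$. Integrating over the intermediate links gives a factor $\ex^{2s(1+1/n)}\le C\ex^{2s}$. Hence $\|a_0\|=\|\kappa\|\le C\tau/n$.

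\smallskip\noindent\emph{The operator $\Phi[a_0,1]$.}
Let $K^\circ$ be $K$ without the two crossing terms at $x$ and $y$. Let $K^\bullet$ be $K$ without all seven terms that involve $x$ or $y$. Set
\begin{gather*}
S^\circ_t=\ex^{t(K^\circ-\lambda)},\qquad G_t=\ex^{t(K^\bullet+1-\lambda)},\\
K'=K^\circ+h_{xx'}+h_{yy'}-\lambda-1,\qquad W_r=\ex^rh_{yy'}S^\circ_rh_{xx'}V .
\end{gather*}
Summing over the labels and the intermediate links of $\gamma$, we find
\begin{equation}
\label{response}
\Phi[a_0,1]=\int S^\circ_{\tau-t_2}W_{r'}^*\,\ex^{sK'}\,W_rS^\circ_{t_1}\,\dd t_1\dd t_2\dd r\,\dd r' .
\end{equation}

We have $K^\circ\le\lambda+C/n$. Since $K\ge K^\bullet+Q_e-C/n$, we also have $K^\bullet+1\le\lambda+C/n$. The bound on four edges with a common site, applied at $x$ and at $y$, then gives $K'\le C/n$. So the semigroups $S^\circ_t$, $G_t$, $\ex^{tK'}$ are bounded by $C$ for $t\le n$.

Let $J=|\psi_{xx'}\otimes\psi_{yy'}\rangle\langle\psi_{xy}|$, so that $J^*J=Q_e$. By \eqref{almost} and the Duhamel formula,
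\begin{equation}
\label{duhamel}
\begin{gathered}
S_tQ_e=G_tQ_e+O(t/n),\qquad S^\circ_tQ_e=G_tQ_e+O(t/n),\\
\ex^{sK'}J=JG_s+O(s/n).
\end{gathered}
\end{equation}

We claim that $W_r=n^{-1}JG_r+O(n^{-2})$. Note that $\|h_{xx'}V\|\le2/n$ and $\|Q_{yy'}V\|=1/n$. Using the first bound, we may replace $h_{yy'}$ by $Q_{yy'}$. We may then delete the terms at $y$ from $K^\circ$, by the Duhamel formula and \eqref{almost}. Both steps make an error $O(n^{-2})$.

Now $Q_{yy'}$ commutes with everything between it and $V$. Using the second bound, we may in the same way replace $h_{xx'}$ by $Q_{xx'}$, and delete the terms at $x$. The claim follows because $Q_{xx'}Q_{yy'}V=n^{-1}J$.

By the claim and \eqref{duhamel}, the integrand in \eqref{response} is $n^{-2}(Q_eS_\tau+O(\tau/n))$. The domain of integration has volume $\tau^2/16$. So we can take $a=16n^2\tau^{-2}a_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop probe}]
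If $e$ is a crossing edge, let $a$ be multiplication by the sum of $b_\alpha w_0(t)$ over the links on $e$. Then $\Phi[a,1]=[B_e]$, and $\Phi[a,a]=\Phi[a^2,1]$ is bounded.

By linearity, it remains to treat $B_e$ for $e=\{x,y\}$ inside column $0$, and the sum $B_{(x)}=\sum_{e\ni x}B_e$ for $x$ in column $0$.

\smallskip\noindent\emph{Case 1: $\delta\ge8/t_0$.}
For $B_{(x)}$ we take $a=1$. Indeed, the operator $N=1+\frac7n-K_x$ is positive, and Lemma \ref{lem monomer} gives $\|N^{1/2}S_t\|^2\le C/t+C/n$. Hence $[N]=O(1/t_0)$, and $[B_{(x)}]=[1]+O(\delta)$.

For $B_e$, cut the slot into $\lfloor1/\delta\rfloor$ windows of equal length $\tau$. Let $a_i$ be the operator of Lemma \ref{lem slow} in window $i$. Let $p_i\le C\delta$ be the integral of $w_0$ over that window, and take $a=\sum_ip_ia_i$. Since $\|[S_t,Q_e]\|\le Ct/n$, we have $\Phi[a,1]=[B_e]+O(\delta)$.

For $i\ne j$, the operators $\Phi[a_i,a_j]$ and $\Phi[a_i^*,a_j^*]$ are bounded by $C$. Indeed, they factorize over the windows, and each factor is $S_\tau$ or has the form $\Phi[a_k,1]$ or $\Phi[1,a_k]$. Therefore
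\[
\|a\|_*^2\le C+\sum_ip_i^2\|a_i\|^2\le C/\delta .
\]

\smallskip\noindent\emph{Case 2: $\delta<8/t_0$.}
Let $s=\delta^{1/12}$ and $i_0\in\{0,1\}$. By scaling, there is a function $g$ on $[0,s]$, with $|g|\le Cs^{-2}$, such that $\int g(r)r^i\dd r=1[i=i_0]$ for $0\le i\le12$.

Let $\mathsf c_x^\alpha(t)$ be the annihilation operator of a link with label $\alpha$ on the crossing edge at $x$. Acting on $M$, it inserts $C^\alpha_x$ at time $t$. For $B_e$, take $i_0=0$ and
\[
a=\sum_\alpha b_\alpha\iint w_0(t)g(r)\,\mathsf c_y^\alpha(t+r)\,\mathsf c_x^\alpha(t)\,\dd r\,\dd t .
\]
Then $\Phi[a,1]=\int g(r)F(r)\dd r$, where
\[
F(r)=\sum_\alpha b_\alpha\int w_0(t)\,S_{t_0-t-r}C_y^\alpha S_rC_x^\alpha S_t\,\dd t,\qquad F(0)=[B_e].
\]
For $B_{(x)}$, take $i_0=1$ and $y=x$, and replace $b_\alpha$ by the number $b'_\alpha$ defined by $b'_\alpha C^\alpha=-(1+u)^{-1}(C^\alpha)^*$. By \eqref{def B}, we then have
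\[
F'(0)=[K-(1+u)^{-1}\Psi_x(K)]=[B_{(x)}].
\]

In both cases, a derivative in $r$ replaces $C_y^\alpha$ by its commutator with $K$. By locality and the label bound, $\|F^{(13)}\|\le C$. Taylor's formula shows that $\Phi[a,1]=F^{(i_0)}(0)+O(s^{12})$, as required.

It remains to bound the cost. The label bound gives $\|aR\|^2\le C\|g\|_1^2\le Cs^{-2}$. Write $a=\frac12\iint\kappa\,\mathsf c\,\mathsf c$, with $\kappa$ a symmetric kernel on the one-link space. There are $n^2$ labels, so
\[
\|\kappa\|\le\frac C{t_0s},\qquad\|\kappa\|_{\rm HS}^2\le\frac{Cn^2}{t_0s^3}.
\]
The canonical commutation relations give
\[
aa^*\le a^*a+\|\kappa\|^2\mathcal N+\tfrac12\|\kappa\|^2_{\rm HS},
\]
where $\mathcal N$ counts the links on the crossing edges at $x$ and $y$. We have $\langle R,\mathcal NR\rangle\le Ct_0$. Since $n\le C/\delta$ in this case, we obtain $\|a\|_*^2\le Cns^{-3}\le C\delta^{-5/4}$.
\end{proof}

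\subsection{Proof of Theorem \ref{thm sym}}
\label{sec products}

By linearity, it is enough to consider one product $[X_m]\cdots[X_1]$, where each $X_i$ is a $B_e$ or the identity. Let $a_{i,j}$ be the operator of Proposition \ref{prop probe} for $X_i$, with $\delta=2^{-j}$. (Take $a_{i,j}=1$ if $X_i=1$.) Set $\Delta_{i,j}=a_{i,j}-a_{i,j-1}$, with $a_{i,-1}=0$. Then
\[
\sum_{j\ge0}\Phi[\Delta_{i,j},1]=[X_i],\qquad\|\Phi[\Delta_{i,j},1]\|\le C2^{-j},\qquad\|\Delta_{i,j}\|_*\le C2^{5j/8}.
\]
For an integer $k\ge1$, let
\[
a=\sum_{j_1+\dots+j_m\le k}\Delta_{1,j_1}\otimes\dots\otimes\Delta_{m,j_m}.
\]
Then $\Phi[a,1]=[X_m]\cdots[X_1]+O(k^m2^{-k})$. By \eqref{submult}, $\|a\|_*\le Ck^m2^{5k/8}$.

A real unit vector $X$ in the range of $P_\eps$ satisfies $1-\langle X,S_{mt_0}X\rangle\le m\eps$. So Lemma \ref{lem polar} gives
\[
|\langle X,\bD X\rangle|\le Ck^m\bigl(2^{-k}+2^{5k/8}\sqrt\eps\bigr).
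\]
Choose $2^{-k}$ of order $\eps^{4/13}$. The theorem follows, because $\frac4{13}>\frac3{10}$ and $\bD$ is real and symmetric. \qed

\section{Infrared bounds}
\label{sec IR}

For $p\in(\frac{2\pi}L\Z/2\pi\Z)^2$, let $\hat X(p)=|\Lambda|^{-1}\sum_x\ex^{-\ii p\cdot x}X_x$. Then $\sum_p\|\hat X(p)\Omega\|^2=\|X\Omega\|^2$. We call the map $x_1\mapsto-x_1$ the \emph{mirror}.

\begin{proposition}
\label{prop IR}
Let $N\ge2$ be an integer.
\begin{itemize}
\item[(a)] For every $f$ and $p$, we have $\langle\hat A_f(p)^*\cE\hat A_f(p)\rangle\le C/|\Lambda|$. In particular,
\[
\|(1-P_{1/N})\hat A_f(p)\Omega\|^2\le CN/|\Lambda| .
\]
\item[(b)] Suppose that the edges of $f$ touch column $0$, and that the mirror maps $f$ to $\sigma f$, with $\sigma=\pm1$. Let $p_\sigma\in\{0,\pi\}$ satisfy $\ex^{\ii p_\sigma}=\sigma$. Then, for $R\ge1$,
\[
\sum_{p:\ \frac1{2R}<|p_1-p_\sigma|\le\frac1R}\|P_{1/N}\hat\bO_f(p)\Omega\|^2\le C\bigl(RN^{-3/5}+N^{-1}\bigr).
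\]
\item[(c)] For $e=\{0,\uv_2\}$ and every $p_1$,
\[
|1-\ex^{\ii p_1}|^2\sum_{p_2}\|P_{1/N}\hat B_e(p)\Omega\|^2\le CN^{-3/5}/L .
\]
\end{itemize}
The same statements hold with the two coordinates exchanged.
\end{proposition}

\begin{proof}
(a) Write $A=A_f$. The expectation is at most $\langle[\hat A^*,[\cE,\hat A]]\rangle$. By \eqref{almost}, the operator $[A_x,[\cE,A_y]]$ is bounded by $C$, and it vanishes unless $|x-y|\le C$.

(b) Let $\bar O$ be the average of $O_f$ over its $N$ time translates by $0,mt_0,\dots,(N-1)mt_0$. Let $c(j)=\E[\bar O\,\bar O_{j\uv_1}]$, and write $\bO=\bO_f$. We separate the pairs of distinct time intervals from the coinciding ones. By \eqref{intensity},
\begin{equation}
\label{split}
c(j)=\langle\bO\,F_N\,\bO_{j\uv_1}\rangle+c'(j),\qquad F_N=\frac1{N^2}\sum_{1\le i\ne i'\le N}S_{mt_0}^{|i-i'|-1}.
\end{equation}
The contribution $c'$ of the coinciding intervals satisfies $|c'(j)|\le C/N$. Indeed, it is $1/N$ times a bounded number of integrals of time-ordered products of bounded operators, with weights $w_0$ or $w_0^2$. The function $F_N$ of $\cE$ satisfies
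\begin{equation}
\label{FN}
c\,P_{1/N}\le F_N\le C\min\bigl(1,(N\cE)^{-1}\bigr)+C/N .
\end{equation}

Let $D=\bar O-\theta\bar O=\bar O-\sigma\bar O_{\uv_1}$, and let $d$ be as in Lemma \ref{lem odd}. Theorem \ref{thm sym} gives $\|P_\eps\bD\Omega\|^2\le C\eps^{3/5}$. Summing over dyadic ranges of $\cE$ and using \eqref{FN}, we get $\langle\bD F_N\bD\rangle\le CN^{-3/5}$. The analogue of \eqref{split} for $d$, with the Cauchy--Schwarz inequality, then gives $\max_j|d(j)|\le CN^{-3/5}$. By Lemma \ref{lem odd},
\begin{equation}
\label{chat}
|1-\sigma\ex^{\ii p_1}|^2\,\hat c(p_1)=\hat d(p_1)\le CN^{-3/5}.
\end{equation}
On the other hand, \eqref{split} and \eqref{FN} give
\begin{equation}
\label{lower}
\sum_{p_2}\|P_{1/N}\hat\bO(p)\Omega\|^2\le\frac CL\bigl(\hat c(p_1)-\widehat{c'}(p_1)\bigr).
\end{equation}

Fix a smooth even function $\chi\ge0$, equal to $1$ on $\frac12\le|t|\le1$ and supported in $\frac14\le|t|\le2$. Multiply \eqref{lower} by $\chi(R(p_1-p_\sigma))$ and sum over $p_1$. We may assume that the sum in (b) is not empty, so there are at most $CL/R$ terms. By \eqref{chat}, the contribution of $\hat c$ is at most $CRN^{-3/5}$. The Fourier coefficients of the cutoff have $\ell^1$ norm at most $C$, uniformly in $R$ and $L$. So the contribution of $\widehat{c'}$ is at most $C\max|c'|\le C/N$.

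(c) Take $f=\eta_e$ and $\rho=1$, so that $\sigma=1$. In this case
\[
Nc'(j)=\iint w_0(t)w_0(t')\langle B_eS_{|t-t'|}B_{e+j\uv_1}\rangle\,\dd t\,\dd t'+O(1)\,1[j=0].
\]
The first term is positive definite in $j$, so $\widehat{c'}\ge-C/N$. Further, $\bO\Omega=\int w(t)\ex^{-(1-t)\cE}\dd t\,B_e\Omega$, and this multiplier is at least $1/\ex$ when $\cE\le1$. Now use \eqref{chat} and \eqref{lower}.
\end{proof}

\section{Proof of dimerization}
\label{sec proof}

Consider any sequence of parameters $(n,u,L)$, with $n\to\infty$ and $L\to\infty$. We pass to subsequences freely. The constants in Sections \ref{sec limit}--\ref{sec order} do not depend on the sequence. For momenta, $|k|$ denotes the maximum norm.

\subsection{The limiting dimer measure}
\label{sec limit}

The operators $Q_e$ are projections that commute up to $O(1/n)$. So along a subsequence there is a probability measure $\mu$ on configurations $(\eta_e)\in\{0,1\}^{{\rm edges}}$ of $\Z^2$ such that
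\begin{equation}
\label{limit}
\langle A_fA_{f'}\rangle\to\mu(ff')\qquad\text{for all local }f,f'.
\end{equation}
It is invariant under all lattice symmetries. By \eqref{almost} and \eqref{star}, it is supported on dimer coverings.

Write $\eta^i_x$ and $B^i_x$ for the variables of the edge $\{x,x+\uv_i\}$. We label a face by its lower left corner. The \emph{height function} $\zeta$ is defined on the faces, up to a constant, by
\begin{equation}
\label{height}
\begin{aligned}
\zeta(x)-\zeta(x-\uv_1)&=(-1)^{x_1+x_2}(\eta^2_x-\tfrac14),\\
\zeta(x)-\zeta(x-\uv_2)&=-(-1)^{x_1+x_2}(\eta^1_x-\tfrac14).
\end{aligned}
\end{equation}
These equations are consistent because each site is covered by exactly one dimer. The two gradient fields have translation invariant second moments. Let $\sigma_1(\dd k)$ and $\sigma_2(\dd k)$ be their spectral measures. They are the spectral measures of $\eta^2-\frac14$ and $\eta^1-\frac14$, read at momentum $p=k+(\pi,\pi)$.

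\begin{lemma}
\label{lem grad}
For $R\ge1$, $\kappa\in(0,1]$, and $i=1,2$,
\[
\sigma_i\{|k|\le1/R\}\le CR^{-17/8},\qquad\int_{|k_2|\le\kappa}|1+\ex^{\ii k_1}|^2\,\dd\sigma_1\le C\kappa^{3/8}.
\]
\end{lemma}

\begin{proof}
Let $\nu=(\nu_{ij}(\dd p,\dd\mathsf E))$ be the joint spectral measure, in momentum and in the energy $\cE$, of the vectors $(B^i_x-\frac14)\Omega$. It takes values in positive semidefinite $2\times2$ matrices. Its first moment in $\mathsf E$ is bounded, by \eqref{almost}. So it converges weakly along a subsequence, and from now on $\nu$ denotes the limit. Its marginal in $p$ is the spectral measure of $\eta-\frac14$ under $\mu$.

We first study the first moment in $\mathsf E$. The Fourier coefficients of the measure $t^{-1}\int(1-\ex^{-t\mathsf E})\,\nu(\dd p,\dd\mathsf E)$ are the limits of
\[
\frac1t\langle B_e(1-S_{nt})B_{e'}\rangle=\frac1{2t}\bigl\langle[B_e,[B_{e'},S_{nt}]]\bigr\rangle .
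\]
By the Duhamel formula and $[K,B_e]=O(1/n)$, this is at most $C$ in absolute value. If $e$ and $e'$ are at distance more than $2$, then $[B_e,[B_{e'},K]]=0$, and the same formula gives the bound $Ct$. Letting $t\downarrow0$, we obtain by monotone convergence that
\[
\int\mathsf E\,\nu(\dd p,\dd\mathsf E)=\mathsf M(p)\,\dd p ,
\]
where $\mathsf M\ge0$ is a matrix of trigonometric polynomials, with degrees and coefficients bounded by $C$.

Under $\mu$, we have $\sum_i(\eta^i_x+\eta^i_{x-\uv_i}-\frac12)=0$. So the vector $(1+\ex^{-\ii p_1},1+\ex^{-\ii p_2})$ is a null vector of the marginal of $\nu$. By positivity it is a null vector of $\nu$, and hence of $\mathsf M(p)$. Taking $p_1=\pi$ and $p_2\to\pi$ shows that $\mathsf M_{22}(\pi,\pi)=0$. Since $\mathsf M_{22}$ is smooth and nonnegative, $\mathsf M_{22}(k+(\pi,\pi))\le C|k|^2$.

We now split $\sigma_1$ according to whether $\mathsf E<1/N$ or $\mathsf E\ge1/N$. For the first part we use Proposition \ref{prop IR}(c), noting that $|1-\ex^{\ii p_1}|=|1+\ex^{\ii k_1}|$. The second part is at most $N\mathsf M_{22}\,\dd p$. This gives
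\begin{align*}
\sigma_1\{|k|\le1/R\}&\le C\bigl(N^{-3/5}R^{-1}+NR^{-4}\bigr),\\
\int_{|k_2|\le\kappa}|1+\ex^{\ii k_1}|^2\,\dd\sigma_1&\le C\bigl(N^{-3/5}+N\kappa\bigr).
\end{align*}
Take $N$ of order $R^{15/8}$ in the first line, and of order $\kappa^{-5/8}$ in the second. The bound for $\sigma_2$ follows by symmetry.
\end{proof}

\subsection{The height function has bounded variance}

By Lemma \ref{lem grad}, the measures $\sigma_i$ have no atom at $0$. Moreover, the measure
\[
\sigma_\varphi=\frac{\sigma_1+\sigma_2}{|1-\ex^{\ii k_1}|^2+|1-\ex^{\ii k_2}|^2}
\]
satisfies $\sigma_\varphi\{|k|\le1/R\}\le CR^{-1/8}$, and its total mass is at most $C$.

Subtract from $\zeta(x)$ the average of $\zeta$ over a large square centered at the face $x$. By the spectral theorem, this difference converges in $L^2(\mu)$ as the square grows. The limit $\varphi(x)$ has the same gradient as $\zeta$. Its spectral measure is $\sigma_\varphi$, and $|1-\ex^{\ii k_i}|^2\sigma_\varphi=\sigma_i$.

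Let $\bar\varphi_\ell$ be the average of $\varphi$ over the $2\ell$ faces with $x_1\in\{-1,0\}$ and $0\le x_2<\ell$. These faces are adjacent to column $0$. For $\kappa\le1/R$, divide the momenta into the set $|k|\le1/R$, the rest of the strip $|k_2|\le\kappa$, and the remainder. Lemma \ref{lem grad} gives
\[
\mu(\bar\varphi_\ell^2)\le C\bigl(R^{-1/8}+R^2\kappa^{3/8}+(\ell\kappa)^{-2}\bigr).
\]
Choosing $R$, $\kappa$, and $\ell$ in this order, we see that
\begin{equation}
\label{line}
\mu(\bar\varphi_\ell^2)\to0\quad\text{as }\ell\to\infty,\text{ uniformly over all limits }\mu .
\end{equation}

\subsection{The order parameter}
\label{sec order}

Let
\[
\vartheta=2\pi\varphi(0)+\frac\pi4,\qquad Z=\sin\vartheta .
\]
By \eqref{height}, the following symmetries move the height function and reverse its sign: the unit translations, the maps $x_i\mapsto-x_i$, and the exchange $x_1\leftrightarrow x_2$. They act on $\varphi$ in the same way. Since $\eta_e$ is an integer, we have
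\[
\varphi(\pm\uv_1)\equiv\varphi(0)+\tfrac14,\qquad\varphi(\pm\uv_2)\equiv\varphi(0)-\tfrac14\pmod 1 .
\]
Modulo $2\pi$, the symmetries therefore act as follows:
\begin{itemize}
\item translation by $\uv_1$, and $x_1\mapsto-x_1$, send $\vartheta$ to $-\vartheta$;
\item translation by $\uv_2$, and $x_2\mapsto-x_2$, send $\vartheta$ to $\pi-\vartheta$;
\item the exchange $x_1\leftrightarrow x_2$ sends $\vartheta$ to $\frac\pi2-\vartheta$.
\end{itemize}
Thus $Z$ has momentum $(\pi,0)$. It is odd under $x_1\mapsto-x_1$ and even under $x_2\mapsto-x_2$. Also $\mu(\sin^2\vartheta)=\mu(\cos^2\vartheta)$, so $\mu(Z^2)=\frac12$.

We now approximate $Z$ by local functions. By \eqref{height}, the difference $\varphi(0)-\bar\varphi_\ell$ is an affine function of finitely many $\eta_e$, all on edges that touch column $0$. Fix one such expression, and let $f$ be the odd part, under $x_1\mapsto-x_1$, of
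\[
\sin\bigl(2\pi(\varphi(0)-\bar\varphi_\ell)+\tfrac\pi4\bigr).
\]
Define $f'$ in the same way from the faces adjacent to the row $x_2=0$, taking the even part under $x_2\mapsto-x_2$. Given $\eps_1>0$, by \eqref{line} we can fix $\ell$ such that
\begin{equation}
\label{approx}
\|f-Z\|_{L^2(\mu)}\le\eps_1,\qquad\|f'-Z\|_{L^2(\mu)}\le\eps_1
\end{equation}
for every limit $\mu$. The observable in Theorem \ref{thm main} is $A=A_f$.

\subsection{Proof of Theorem \ref{thm main}}

Choose $\eps_1\in(0,\frac12)$ such that $(2^{-1/2}-\eps_1)^2-9\eps_1^2>\frac12-\eps$, and fix $f,f'$ as above. Since $|f|\le1$, we can write $1-f^2=g^2$ with $g$ real. Then $A^2+A_g^2=1+O(1/n)$, which gives the bound on $\|A\|$.

Write $s(k)=\|\hat A(k+(\pi,0))\Omega\|^2$. We must bound $s(0)$ from below. If the theorem were false, there would be a sequence with $n,L\to\infty$ along which $s(0)<\frac12-\eps$. Let $\mu$ be a limit along a subsequence. By \eqref{limit} and \eqref{approx},
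\begin{equation}
\label{total}
\lim\sum_ks(k)=\mu(f^2)\ge(2^{-1/2}-\eps_1)^2 .
\end{equation}

\smallskip\noindent\emph{Momenta away from $0$.}
Let $R_0$ be a power of $2$. The measures defined by $s$ converge weakly to the spectral measure of $f$ under $\mu$, shifted by $(\pi,0)$. As $Z$ has momentum exactly $(\pi,0)$, we get
\begin{equation}
\label{far}
\limsup\sum_{|k|>1/R_0}s(k)\le\|f-Z\|^2_{L^2(\mu)}\le\eps_1^2 .
\end{equation}

\smallskip\noindent\emph{Small nonzero momenta.}
Let $R\ge R_0$ be a power of $2$, and consider the shell $\frac1{2R}<|k|\le\frac1R$. It contains at most $C|\Lambda|/R^2$ momenta. Let $N=\lceil R^{15/8}\rceil$. If $|k_1|\ge|k_2|$, we use
\[
s(k)\le\|(1-P_{1/N})\hat A\Omega\|^2+2\|P_{1/N}\hat\bO_f\Omega\|^2+2\|(\hat A-\hat\bO_f)\Omega\|^2 ,
\]
with all transforms evaluated at $k+(\pi,0)$. If $|k_1|<|k_2|$, we use the same inequality with $f'$ in place of $f$.

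Proposition \ref{prop IR}(b) applies to $f$ in the first direction, with $\sigma=-1$. It applies to $f'$ in the second direction, with $\sigma=1$. Together with part (a), it shows that the first two terms contribute at most
\[
C\bigl(NR^{-2}+RN^{-3/5}+N^{-1}\bigr)\le CR^{-1/8}
\]
to the sum over the shell. Summing over all shells gives
\[
\sum_{0<|k|\le1/R_0}s(k)\le CR_0^{-1/8}+2\|(A-\bO_f)\Omega\|^2+2\|(A-\bO_{f'})\Omega\|^2 ,
\]
where $C$ depends only on $f$, $f'$, and $\rho$. By \eqref{close}, \eqref{limit}, and \eqref{approx},
\begin{equation}
\label{near}
\limsup\sum_{0<|k|\le1/R_0}s(k)\le CR_0^{-1/8}+2(C_f\rho)^2+2(2\eps_1+C_{f'}\rho)^2 .
\end{equation}

Subtract \eqref{far} and \eqref{near} from \eqref{total}. Let $R_0\to\infty$, and then $\rho\to0$. We obtain
\[
\liminf s(0)\ge(2^{-1/2}-\eps_1)^2-9\eps_1^2>\tfrac12-\eps ,
\]
which is a contradiction. \qed

\subsection{Proof of Theorem \ref{thm states}}

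We use the trial state of Horsch and von der Linden \cite{HL}; see also \cite{KT}. Fix $n\ge n_0$ and $u$. Let $X=\hat A(\pi,0)$ and $x_*=\langle X^2\rangle^{1/2}$, so that $x_*\ge\frac12$ for $L\ge L_0$. Translation by $\uv_1$ reverses the sign of $X$, so its odd moments vanish. Hence
\[
\omega_L(\cdot)=\tfrac12\bigl\langle(1+X/x_*)\,\cdot\,(1+X/x_*)\bigr\rangle
\]
is a state. It is invariant under $O(n)$ and under translations by $2\uv_1$ and $\uv_2$. It satisfies
\[
\omega_L(A_0)-\omega_L(A_{\uv_1})=2\omega_L(X)=2x_*\ge1 .
\]

By Proposition \ref{prop IR}(a), the energy of $\omega_L$ exceeds the ground state energy by at most $C/|\Lambda|$. Any limit point $\omega$ as $L\to\infty$ is therefore a periodic state of minimal energy density. For finite-range interactions, such a state is a ground state of the infinite system \cite{BKR}.

The state $\omega$ differs from its translate by $\uv_1$, and neither is invariant under that translation. Their rotations by $\pi/2$ are invariant under it. So the four states are distinct. \qed

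\end{document}
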